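# Flat guided bands in open periodic waveguides

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Schrödinger operator whose bounded potential is periodic in every direction has absolutely continuous spectrum. We show that this can fail when the potential is periodic along one line only. For every $\beta>0$ we construct a smooth doubly periodic medium in the plane and a smooth line defect, decaying like $e^{-\beta|x_2|}$, which create an exactly flat guided band inside a spectral gap. The example applies to the Schrödinger equation and to the Helmholtz equation with a positive refractive index. We also prove that a defect which decays faster than every exponential has no bound states at any energy. Both proofs decompose the Green's function into finitely many Floquet modes and a rapidly decaying remainder.

**Keywords:** open periodic waveguides, spectral decomposition, flat bands, absolute continuity

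## 1 Introduction

An open periodic waveguide is a medium which repeats along a line and is not enclosed by walls. A standard example is a line defect in a crystal. Its guided waves form bands, and a band transports energy only if it is not constant. For a bounded potential which is periodic in all directions, constant bands are excluded by the theorem of Thomas [13]. It is natural to ask whether periodicity in some of the directions is enough. Operators of this kind already appear in the theory of surface states [1], and for photonic crystal waveguides the question was raised by Kuchment and Ong [12]; see also the survey [11]. The difficulty is that the period cell is unbounded. The cell problems therefore have essential spectrum, which obstructs the continuation to complex quasi-momenta.

Several positive answers are known. Filonov and Klopp proved absolute continuity for superexponentially decaying perturbations of a homogeneous background [6, 7], and Exner and Frank treated leaky wires [2]. For a doubly periodic background in the plane, Hoang and Radosz [9] proved that a line defect of bounded width creates no bound states. In the other direction, eigenvalues may occur when the leading coefficients are rough [5]. Flat edge bands also occur in tight-binding models of graphene, and continuum models approximate them [3]. To our knowledge, for the Laplacian with a general bounded, partially periodic potential, neither a proof nor a counterexample has been given.

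In this paper we answer the question in the negative. Theorem 9 gives a smooth planar medium with a line defect which has an isolated eigenvalue of infinite multiplicity. The defect decays at any prescribed exponential rate. Theorem 3 shows that this is the right scale: for each background and energy, a sufficiently large rate excludes bound states. This extends the absence of bound states in [9] to defects of unbounded width.

The method comes from the spectral decomposition used by Zhang [14, 15] to approximate Dirichlet-to-Neumann maps. There a contour in the Floquet–Bloch inversion formula is shifted. The residues give finitely many Floquet modes, and the remaining integral decays at a known, much faster rate. We use the decomposition to design the medium. In our background there are just two slowly decaying modes on each side of the defect, and the ratio of a decaying and a growing multiplier is a conformal coordinate. In this coordinate the $n$-th row of the defect controls the $n$-th Fourier coefficient of the dispersion function, so all coefficients can be cancelled at once. The background is a mesh of thin walls, of the type studied by Figotin and Kuchment [4]. The proof of Theorem 3 follows the continuation scheme of [9], with a localization of Floquet exponents like the one in [10].

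The paper has four further sections. Section 2 fixes the model. Section 3 treats rapidly decaying defects. In Section 4 we build the background and decompose its Green's function, and in Section 5 we construct the flat band.

## 2 Mathematical model and notations

We study the equation
$$\Delta u+(q_0+p)u=0\quad\text{in }\mathbb R^2.\tag{1}$$

**Assumption 1.** The functions $q_0$ and $p$ are real and bounded. The background $q_0$ is $\mathbb Z^2$-periodic. The defect $p$ is $1$-periodic in $x_1$, and $|p(x)|\le Ce^{-\beta|x_2|}$ for some $\beta>0$.

A *bound state* is a nonzero solution $u\in H^2(\mathbb R^2)$ of (1). With $q_0=E-V_0$ and $p=-W$, it is an eigenfunction of $-\Delta+V_0+W$ with eigenvalue $E$. When $q_0$ and $q_0+p$ are bounded below by positive constants,(1) is the Helmholtz equation, with the wave number absorbed into the refractive index.

We write $(f,g)=\int fg$, without complex conjugation, and $X^T$ for the transpose with respect to this form. The operator $u\mapsto (u,g)f$ is denoted by $|f\rangle\langle g|$.

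Besides standard Floquet–Bloch theory [11], we use the Rouché theorem of Gohberg and Sigal [8]. Let $Y$ be a holomorphic family of Fredholm operators near the closure of a bounded domain, invertible on the boundary. Its characteristic values are the points where it is not invertible. If $Y_1$ is holomorphic and $\|Y^{-1}Y_1\|<1$ on the boundary, then $Y$ and $Y+Y_1$ have the same number of characteristic values in the domain, counted with algebraic multiplicity. A characteristic value of multiplicity one is a simple pole of the inverse. If $Y$ depends holomorphically on a parameter, so does the sum of the values of any holomorphic function over the characteristic values.

## 3 Rapidly decaying defects

### 3.1 Cell problems and Floquet exponents

Let $D_j=-i\partial_j$ and $\mathbb T=\mathbb R/\mathbb Z$. For $k,\xi\in\mathbb C$ define
$$A(k,\xi)=(D_1+k)^2+(D_2+\xi)^2-q_0:\ H^2(\mathbb T^2)\to L^2(\mathbb T^2).$$
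The characteristic values $\xi$ of $A(k,\cdot)$ are the *Floquet exponents*. They form a $2\pi$-periodic set, and we count them modulo $2\pi$.

**Lemma 2.** *Let $k_0\in\mathbb R$ and $\mathcal U=\{k:|\operatorname{Re}k-k_0|<1/2\}$. There is $\tau\in(\|q_0\|_\infty,\|q_0\|_\infty+2\pi]$ with the following properties.*

*(i) For $k\in\mathcal U$ there is no exponent on the lines $\operatorname{Im}\xi=\pm\tau$. Outside a discrete set $\mathcal B\subset\mathcal U$, the finitely many exponents between these lines have multiplicity one and are locally holomorphic in $k$.*

*(ii) Let $k=k_0+i\sigma$ with $\sigma\in\pi/2+\pi\mathbb N$ large. Then $k\notin\mathcal B$. Each exponent between the lines is the only one in a disc of radius $1/2$ lying between them. On the boundaries of these discs, and on the two lines, $\|A(k,\xi)^{-1}\|\le4/\sigma$.*

*Proof.* For $q_0=0$ the eigenvalues of $A(k,\xi)$ are the products $l_+l_-$, where
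$$l_\pm=\xi+2\pi m\pm i(k+2\pi n),\qquad m,n\in\mathbb Z.$$
Let $Z(k)$ be the set of $\xi$ at which one of these factors vanishes. Looking at $l_++l_-$ and $l_+-l_-$ gives
$$|l_+l_-|\ge\operatorname{dist}(\xi,Z(k))\,\max(|\operatorname{Im}\xi|,|\operatorname{Im}k|).\tag{2}$$

The interval $(\|q_0\|_\infty,\|q_0\|_\infty+2\pi]$ contains an even and an odd multiple of $\pi$. One of them is at distance at least $\pi/2$ from $\pm k_0+2\pi\mathbb Z$, and we call it $\tau$. For $k\in\mathcal U$ the lines $\operatorname{Im}\xi=\pm\tau$ are at distance more than $1$ from $Z(k)$. By (2) and a Neumann series, $A(k,\xi)$ is invertible on them. Hence the numbers $e^{i\xi}$, for the exponents between the lines, are the roots of a monic polynomial with coefficients holomorphic in $\mathcal U$. Let $\mathcal B$ be the zero set of its discriminant.

For $k$ as in (ii), $Z(k)$ consists of the points $\mp\sigma\pm i(k_0+2\pi n)+2\pi m$. They are simple characteristic values of the free operator, and they are at least $\pi$ apart. Outside the discs of radius $1/2$ around them, (2) gives $|l_+l_-|\ge\sigma/2$. For $\sigma>4\|q_0\|_\infty$, a Neumann series and the Rouché theorem yield (ii). In particular the discriminant is not identically zero, which completes (i). ∎

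### 3.2 Absence of bound states

**Theorem 3.** *Suppose Assumption 1 holds with $\beta>2\|q_0\|_\infty+4\pi$. Then (1) has no bound state. In particular, if $V_0$ is bounded and $\mathbb Z^2$-periodic, and $W$ is $1$-periodic in $x_1$ and bounded by $C_\beta e^{-\beta|x_2|}$ for every $\beta$, then $-\Delta+V_0+W$ has no eigenvalues.*

*Proof.* Suppose there is a bound state. The Floquet–Bloch transform in $x_1$ gives a set $\mathcal E\subset\mathbb R$ of positive measure such that, for $k\in\mathcal E$, some nonzero $u\in H^2(\mathbb T\times\mathbb R)$ satisfies
$$\big((D_1+k)^2+D_2^2-q_0\big)u=f,\qquad f=pu.$$
Apply Lemma 2 at a density point $k_0$ of $\mathcal E$. Choose another density point $k_1\in\mathcal U\setminus\mathcal B$, and label the exponents between the lines as $\xi_j(k)$ near $k_1$.

Put $\hat f(\xi)=\sum_{n}e^{-i\xi(x_2+n)}f(x_1,x_2+n)$. This is holomorphic for $|\operatorname{Im}\xi|<\beta/2$, and $\beta/2>\tau$. For almost every real $\xi$ we have $\hat u(\xi)=A(k,\xi)^{-1}\hat f(\xi)$. The right-hand side is meromorphic, and it has no real poles because $\hat u$ is square integrable. Shifting the contour in the inversion formula gives
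$$u=G_I(k)f:=\frac1{2\pi}\Big(\int_{-\pi+i\tau}^{\pi+i\tau}+\sum_{j\in I}\oint_{\xi_j(k)}\Big)e^{i\xi x_2}A(k,\xi)^{-1}\hat f(\xi)\,d\xi,\tag{3}$$
where $I=\{j:\operatorname{Im}\xi_j(k)>0\}$. In particular $f\neq0$. Only finitely many sets $I$ are possible, so one of them occurs for a sequence of distinct points of $\mathcal E$ converging to $k_1$.

Fix this $I$ and set
$$T(k)=e^{\beta|x_2|/2}\,p\,G_I(k)\,e^{-\beta|x_2|/2}.$$
Since $\beta/2>\tau$, this is a holomorphic family of compact operators on $L^2(\mathbb T\times\mathbb R)$. Its norm is at most a constant times the supremum of $\|A^{-1}\|$ on the contours. The family continues along every path in $\mathcal U\setminus\mathcal B$, by following the selected exponents.

By (3), $1-T(k)$ fails to be invertible on a sequence converging to $k_1$. By the analytic Fredholm theorem, it fails to be invertible at every point of every such path. Now let the path end at a point $k_0+i\sigma$ from Lemma 2(ii). Whichever exponents are selected there, $\|T\|\le C/\sigma$ with $C$ independent of $\sigma$. This is a contradiction for large $\sigma$. ∎

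## 4 The periodic background

In Sections 4 and 5 the crystal has a large period $a$, and the defect runs along the diagonal $x_1+x_2=0$. We return to the normalization of Assumption 1 at the end.

### 4.1 The one-dimensional problem

Fix $v\in C_c^\infty(-1,1)$ with $v\le0$ and the following properties.

(a) The operator $-d^2/dt^2+v$ on $\mathbb R$ has exactly one negative eigenvalue $-\kappa_0^2$. Let $\phi>0$ be its normalized eigenfunction.

(b) The equation $-u''+vu=0$ has no nonzero bounded solution.

(c) The transfer matrix $M_v$ across $[-1,1]$ at energy $\kappa_0^2$, acting on $(u,u'/\kappa_0)$, is not a rotation.

The potential $-2\delta$ has these properties with $\kappa_0=1$. So does a sufficiently narrow nonpositive mollification, because the transfer matrices converge locally uniformly in the energy. For (a), note that the zero-energy solution which is constant on the left has exactly one zero.

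By (c) and the polar decomposition, some rotation times $M_v$ has eigenvalues $c$ and $1/c$ with $0<c<1$. Free propagation over a length $a-2$ at energy $\kappa_0^2$ is a rotation through the angle $\kappa_0(a-2)$. We let $a$ run through a progression $a_0+2\pi\kappa_0^{-1}\mathbb N$ which realizes the chosen rotation. Limits are taken as $a\to\infty$ in this progression, and constants $C$ do not depend on $a$. Define
$$v_a=\sum_{j\in\mathbb Z}v(\cdot-ja),\qquad h=-\frac{d^2}{dt^2}+v_a,$$
$$\lambda=a^{-2},\qquad \eta=e^{-\kappa_0a/4},\qquad \mathbb D=\{|E+\kappa_0^2|<\lambda\}.$$

For $f\in L^2(-1,1)$, let $g_j(E)f$ be the restriction of $\big((h-E)^{-1}f\big)(\cdot+ja)$ to $(-1,1)$. Then $g_{-j}=g_j^T$. Let $g^{\rm w}(E)$ be the resolvent of the single well, cut off to $(-1,1)$ on both sides.

**Lemma 4.** *For large $a$ the following statements hold.*

*(i) The set $\{\operatorname{Re}E\le\lambda/2\}\setminus\mathbb D$ does not meet $\sigma(h)$. On the line $\operatorname{Re}E=\lambda/2$,*
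$$\|g_j(E)\|\le C(1+|E|)^{-1}(C/a)^{|j|},$$
*and $g_0(\lambda/2+it)$ has a norm limit for every real $t$.*

*(ii) On $\partial\mathbb D$ we have $\|g_0-g^{\rm w}\|\le\eta$, and $\|g_j\|\le\eta^{|j|}$ for $j\ne0$. Let $\omega$ be holomorphic near $\overline{\mathbb D}$, with $C^{-1}\le|\omega|\le C$. Then $\sum_j\omega(E)^{-j}g_j(E)$ extends from $\partial\mathbb D$ to a meromorphic function in $\mathbb D$. It has exactly one pole, which is simple, and the residue is $-|\phi\rangle\langle\phi|+O(\eta)$. The pole and residue depend holomorphically on any parameter on which $\omega$ depends holomorphically.*

*(iii) The disc $\lambda-\overline{\mathbb D}$ does not meet $\sigma(h)$. On it,*
$$g_j(E)=c(E)^j\,|f_+(E)\rangle\langle f_-(E)|\qquad(j\ge1)$$
*with holomorphic $c(E)$ and $f_\pm(E)$. Uniformly on this disc, $c(E)\to c$, $f_\pm(E)\to f_\pm^\infty$ and $g_0(E)\to g^\infty$. The limits do not depend on $E$, and $f_\pm^\infty$ are nonzero real solutions of $-f''+vf=\kappa_0^2f$.*

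*Proof.* Let $\operatorname{Re}E\le\lambda/2$, and write $E=-\kappa^2$ with $\operatorname{Re}\kappa\ge0$. Define $N(\kappa):H^1(-1,1)\to H^1(-1,1)'$ by the form
$$\int_{-1}^1\big(u'\chi'+(v+\kappa^2)u\chi\big)\,dt+\kappa\,u(1)\chi(1)+\kappa\,u(-1)\chi(-1).$$
Its inverse gives $g^{\rm w}(E)$. We use the norm $(\|u'\|^2+(1+|E|)\|u\|^2)^{1/2}$ and its dual.

In our region $|\operatorname{Im}\kappa|\le\operatorname{Re}\kappa+1/a$. For large $|\kappa|$ the form, multiplied by $e^{-i\arg\kappa}$, is uniformly coercive. For bounded $\kappa$, properties (a) and (b) show that the only singularity is the simple pole at $\kappa_0$. Hence
$$\|N(\kappa)^{-1}\|\le C(1+|\kappa-\kappa_0|^{-1}).$$

The free interval between two wells has length $\ell=a-2$. Its Dirichlet-to-Neumann matrix is
$$\frac{\kappa}{\sinh\kappa\ell}\begin{pmatrix}\cosh\kappa\ell&-1\\-1&\cosh\kappa\ell\end{pmatrix}.$$
Since $\kappa\coth\kappa\ell-\kappa=e^{-\kappa\ell}\kappa/\sinh\kappa\ell$, the equation $(h-E)u=f$ with $f$ supported in the wells is equivalent to
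$$(N+B_0)u_j+B_+u_{j+1}+B_-u_{j-1}=f_j,\qquad \|B_0\|+\|B_\pm\|\le C\Big|\frac\kappa{\sinh\kappa\ell}\Big|.\tag{4}$$
Here $u_j$ and $f_j$ are the restrictions to the $j$-th well.

Because $\operatorname{Re}(\kappa\ell)^2\ge-1/2$, the last bound is at most $C/a$. For $|\kappa-\kappa_0|\le\kappa_0/4$ it is at most $\eta^2$. Thus a Neumann series solves (4) outside $\mathbb D$. It excludes nonzero quasi-periodic solutions of the homogeneous equation, and so excludes spectrum. Reaching the $j$-th well takes at least $|j|$ factors $B_\pm$. This proves (i). It also proves the bounds in (ii), since $\|N^{-1}\|\le Ca^2$ on $\partial\mathbb D$.

On $\partial\mathbb D$, equation (4) gives
$$\sum_j\omega^{-j}g_j=(N+B_0+\omega B_++\omega^{-1}B_-)^{-1}.$$
The family $N$ has one characteristic value in $\mathbb D$, of multiplicity one. The Rouché theorem and integration over $\partial\mathbb D$ give the rest of (ii).

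For $E\in\lambda-\overline{\mathbb D}$ we have $a\sqrt E=a\kappa_0+O(1/a)$. The monodromy matrix over $[-1,a-1]$ therefore converges uniformly to the hyperbolic matrix chosen above. Take the Floquet solutions $f_\pm$ with multipliers $c(E)^{\pm1}$, normalized by $f_+f_-'-f_+'f_-=1$. They can be chosen holomorphic and convergent on $[-1,1]$. The Green's kernel is $f_+(t)f_-(t')$ for $t>t'$, and (iii) follows. ∎

### 4.2 Spectral decomposition of the Green's function

The background is
$$q_0(x)=\lambda-v_a(x_1)-v_a(x_2)\ge\lambda>0,\qquad L_0=-\Delta-q_0=h\otimes1+1\otimes h-\lambda.$$
By Lemma 4, $\sigma(h)$ consists of a part $\sigma_0\subset\mathbb D$ and a part $\sigma_1\subset(\lambda/2,\infty)$, and $\lambda-\sigma_0$ does not meet $\sigma(h)$. Hence $\lambda\notin\sigma(h)+\sigma(h)$, and $L_0$ is invertible.

Let $Q=(-1,1)^2$. For $m\in\mathbb Z^2$ define $G_m$ on $L^2(Q)$ by $G_mf=(L_0^{-1}f)(\cdot+am)|_Q$. The sites $m$ with $m_1+m_2=n$ form the *$n$-th row*. The Floquet–Bloch transform along the rows leads to the operators
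$$\mathcal G_n(z)=\sum_{j\in\mathbb Z}z^jG_{(n-j,\,j)},\qquad \mathcal G_{-n}(z)=\mathcal G_n(1/z)^T.\tag{5}$$
Put
$$e_1=f_+^\infty(x_1)\phi(x_2),\qquad \tilde e_1=f_-^\infty(x_1)\phi(x_2),$$
and obtain $e_2,\tilde e_2$ by exchanging $x_1$ and $x_2$. These functions describe evanescent waves along the horizontal and vertical walls.

**Theorem 5.** *Fix $R>1$ and let $\mathbb A=\{1/R<|z|<R\}$. For large $a$, the series (5) converge in $\mathbb A$. For $n\ge1$,*
$$\mathcal G_n(z)=w_1(z)^nA_1(z)+w_2(z)^nA_2(z)+\mathcal R_n(z),\qquad\|\mathcal R_n(z)\|\le(C/a)^n.\tag{6}$$
*All terms are holomorphic, $w_2(z)=z\,w_1(1/z)$, and $w_1(\bar z)=\overline{w_1(z)}$. Uniformly in $\mathbb A$,*
$$w_1\to c,\qquad A_i\to|e_i\rangle\langle\tilde e_i|,\qquad \mathcal G_0\to G^\infty:=\lim G_{(0,0)}.$$

*Proof.* Let $\Pi$ be the spectral projection of $h$ for $\sigma_0$. We claim that $L_0^{-1}=G^{(0)}+G^{(1)}+G^{(2)}$, where
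$$G^{(0)}=\frac1{2\pi i}\int_{\lambda/2-i\infty}^{\lambda/2+i\infty}(h-\lambda+E)^{-1}\otimes(h-E)^{-1}\,dE,$$
$$G^{(1)}=L_0^{-1}(1\otimes\Pi)=-\frac1{2\pi i}\oint_{\partial\mathbb D}(h-\lambda+E)^{-1}\otimes(h-E)^{-1}\,dE,$$
and $G^{(2)}=L_0^{-1}(\Pi\otimes1)$. Indeed, replace the two copies of $h$ by $s_1,s_2\in\sigma(h)$. By residues, the first integral equals
$$\frac{\mathbf 1_{\sigma_1}(s_1)-\mathbf 1_{\sigma_0}(s_2)}{s_1+s_2-\lambda}.$$
The claim follows from the joint spectral theorem.

By Lemma 4(i), $\|G_m^{(0)}\|\le C(C/a)^{|m_1|+|m_2|}$, and $G^{(0)}_{(0,0)}$ converges by dominated convergence. So $G^{(0)}$ contributes at most $(C/a)^n$ to $\mathcal G_n$ for $n\ge1$. Its contribution to $\mathcal G_0$ has a limit independent of $z$.

The contribution of $G^{(1)}$ to $\mathcal G_n$ is
$$-\frac1{2\pi i}\oint_{\partial\mathbb D}\sum_jz^j\,g_{n-j}(\lambda-E)\otimes g_j(E)\,dE.\tag{7}$$
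For $n=0$, Lemma 4(ii) and (iii) show that this tends to $g^\infty\otimes|\phi\rangle\langle\phi|$.

Let $n\ge1$ and put $F=|f_+\rangle\langle f_-|$. For $j<n$ we have $g_{n-j}=c(\cdot)^{n-j}F$. Making this substitution also for $j\ge n$ changes (7) by at most $\sum_{j\ge n}(C\eta)^j$. The integrand then becomes
$$c(\lambda-E)^n\,F(\lambda-E)\otimes\sum_j\omega^{-j}g_j(E),\qquad\omega=c(\lambda-E)/z.$$
By Lemma 4(ii), the sum has one simple pole $E(z)$, with residue $-P(z)$, where $P(z)\to|\phi\rangle\langle\phi|$. The residue theorem gives the term $w_1^nA_1$, with
$$w_1(z)=c(\lambda-E(z)),\qquad A_1(z)=F(\lambda-E(z))\otimes P(z).$$
Uniqueness of the pole gives $w_1(\bar z)=\overline{w_1(z)}$.

Finally, exchange $x_1$ and $x_2$ and replace $j$ by $n-j$. This shows that the contribution of $G^{(2)}$ is $z^n$ times (7) evaluated at $1/z$, with the two variables exchanged. It supplies the term $w_2^nA_2$ and another remainder of the required size. ∎

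## 5 Construction of the flat band

### 5.1 The defect

We use a defect of the form
$$p(x)=\sum_{m_1+m_2\ge0}b_{m_1+m_2}\,\theta(x-am)^2,\tag{8}$$
with a bump $\theta$ and real amplitudes $b_n$. Row $0$ binds one state at each of its sites. Each such state has tails along the horizontal and vertical walls through that site. The tails of two states which are $n$ sites apart cross in row $n$, so $b_n$ adjusts the coupling between them.

**Lemma 6.** *There is a real $\theta\in C_c^\infty(Q)$, supported where $v(x_1)+v(x_2)<0$, such that $1$ is a simple eigenvalue of $K^\infty=\theta G^\infty\theta$. Its real normalized eigenvector $\psi$ satisfies*
$$\gamma:=(\theta\tilde e_1,\psi)\,(\theta\tilde e_2,\psi)\,(\theta e_1,\theta e_2)\ne0.$$

*Proof.* Choose $t$ with $v(t)<0$ and $f_\pm^\infty(t)\ne0$. Let $x^*=(t,t)$, and let $Q'\Subset Q$ be a disc around $x^*$.

The operator $G^\infty$ is real, symmetric and compact, and
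$$(-\Delta+v(x_1)+v(x_2))G^\infty f=f\quad\text{in }Q.$$
By interior regularity it maps $L^2(Q)$ boundedly into $L^\infty(Q')$. By duality, $\|G^\infty f\|_{L^2(Q)}\le C\|f\|_{L^1}$ for $f$ supported in $Q'$.

Let $\Lambda$ be convolution with $-(2\pi)^{-1}\log|x|$, which obeys the same bound. Then $(G^\infty-\Lambda)f$ and its Laplacian are bounded in $L^2(Q)$ by $C\|f\|_{L^1}$. Hence
$$\|(G^\infty-\Lambda)f\|_{L^\infty(Q')}\le C\|f\|_{L^1}.$$

Take a real bump $\theta_1$ with $\|\theta_1\|_{L^2}=1$, and put $\theta_\varepsilon(x)=\varepsilon^{-1}\theta_1((x-x^*)/\varepsilon)$. Rescaling the logarithmic kernel gives, in operator norm,
$$\theta_\varepsilon G^\infty\theta_\varepsilon=\frac{\log(1/\varepsilon)}{2\pi}\,|\theta_\varepsilon\rangle\langle\theta_\varepsilon|+O(1).$$
For small $\varepsilon$ the largest eigenvalue is therefore positive and simple, with eigenvector $\theta_\varepsilon+o(1)$ in $L^2$. The three factors of $\gamma$ tend to $\tilde e_1(x^*)$, $\tilde e_2(x^*)$ and $e_1(x^*)e_2(x^*)$, which are nonzero. Fix a small $\varepsilon$ and multiply $\theta_\varepsilon$ by a constant so that the eigenvalue becomes $1$. ∎

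Fix $0<\rho\le1/4$. We seek the amplitudes for $n\ge1$ in the form
$$b_n=\rho^nd_n,\qquad d=(d_n)_{n\ge1}\in\ell^1.$$
Put $r=(\rho c^2)^{-1}>4$ and apply Theorem 5 with $R=4r$. Let $K_n=\theta\mathcal G_n\theta$. Absorbing $\mathcal R_n$ into the first term of (6), we have for $n\ge1$
$$K_n=w_1^nK_{n,1}+w_2^nK_{n,2},\qquad K_{n,i}\to|\theta e_i\rangle\langle\theta\tilde e_i|,\tag{9}$$
uniformly in $n$ and $z\in\mathbb A$. Moreover $K_0\to K^\infty$ and $K_{-n}(z)=K_n(1/z)^T$.

Eliminating the rows $n\ge1$ will produce the operator
$$\mathcal K(z;d)=K_0+\sum_{\nu\ge1}\ \sum_{n_1,\dots,n_\nu\ge1}b_{n_1}\cdots b_{n_\nu}\,K_{-n_1}K_{n_1-n_2}\cdots K_{n_{\nu-1}-n_\nu}K_{n_\nu}.\tag{10}$$
Our aim is to make its eigenvalue near $1$ independent of $z$.

### 5.2 A conformal coordinate

Define $\zeta_{il}(z)=\rho\,w_i(1/z)w_l(z)$ for $i,l\in\{1,2\}$. Then $\zeta_{21}(z)=\zeta_{12}(1/z)$, and uniformly in $\mathbb A$,
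$$\zeta_{11},\zeta_{22}\to\frac1r,\qquad\zeta_{12}\to\frac zr,\qquad\zeta_{21}\to\frac1{rz}.$$
Let $\mathbb S=\{1/2<|s|<2\}$. For large $a$ and $s\in\mathbb S$, Rouché's theorem shows that $\zeta_{12}(z)=s$ has exactly one solution $z(s)$ in $\{r/3<|z|<3r\}$. It is holomorphic, $z(s)\to rs$ uniformly, and $z(\bar s)=\overline{z(s)}$.

Let $\Gamma$ be the image of the circle $|s|=1$ under $z(\cdot)$. Let $\Omega$ be the annular domain between $\Gamma$ and its image under $z\mapsto1/z$. It contains the unit circle. For large $a$,
$$|\zeta_{il}|\le1\ \text{ on }\overline\Omega,\qquad|\zeta_{11}|,|\zeta_{22}|,|\zeta_{21}|\le\tfrac12\ \text{ on }z(\mathbb S).\tag{11}$$
The first bound follows from the maximum principle.

For a scalar or operator-valued function $X(s)=\sum_jX_js^j$ on the unit circle, put $\|X\|_{\mathcal W}=\sum_j\|X_j\|$. This norm is submultiplicative, and multiplication by $s$ preserves it. If $X$ is holomorphic in $\mathbb S$, Cauchy's estimates give
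$$\|X\|_{\mathcal W}\le C\sup_{\mathbb S}\|X\|.\tag{12}$$

**Lemma 7.** *There is $\delta>0$, independent of large $a$, with the following property. For $\|d\|_{\ell^1}<\delta$, the series (10) converges uniformly on $\overline\Omega$. After the substitution $z=z(s)$ it also converges in $\mathcal W$. In both norms,*
$$\|\mathcal K-K_0\|\le C\|d\|_{\ell^1}.$$

*Proof.* The indices of a term in (10) describe a path which starts and ends in row $0$. Its upward steps and its downward steps have the same total length $n_*$, and
$$n_*\le n_1+\dots+n_\nu.$$
Insert (9) and its transpose. The product of the $K$'s splits into at most $2^{\nu+1}$ summands. Each is a holomorphic operator function $M(z)$ with $\|M\|\le C^{\nu+1}$, multiplied by $n_*$ factors $w_l(z)$ and $n_*$ factors $w_i(1/z)$.

Pair these scalar factors and assign one power of $\rho$ from $b_{n_1}\cdots b_{n_\nu}$ to each pair. The summand becomes
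$$d_{n_1}\cdots d_{n_\nu}\;\rho^{\,n_1+\dots+n_\nu-n_*}\,M(z)\prod_{i,l}\zeta_{il}^{\,m_{il}},\qquad m_{il}\ge0.$$
By (11), its norm on $\overline\Omega$ is at most $C^{\nu+1}|d_{n_1}\cdots d_{n_\nu}|$. In the coordinate $s$, the factor $\zeta_{12}^{m_{12}}$ equals $s^{m_{12}}$ and does not change the $\mathcal W$-norm. The other factors are estimated by (11) and (12), which gives the same bound in $\mathcal W$ with a larger $C$. Summation yields the majorant $C\sum_{\nu\ge1}(C\|d\|_{\ell^1})^\nu$. ∎

Every operator $X$ close to $K^\infty$ has exactly one eigenvalue $\mu(X)$ close to $1$, and it is simple. The function $\mu$ is holomorphic and satisfies
$$\mu(X^T)=\mu(X),\qquad\mu(\bar X)=\overline{\mu(X)},\qquad\mu'(K^\infty)X=(X\psi,\psi).$$
The $j$-linear term of its Taylor series at $K^\infty$ has norm at most $C^j$. Hence $\mu$ also defines a bounded holomorphic map from a fixed $\mathcal W$-neighbourhood of the constant function $K^\infty$ into scalar functions of finite $\mathcal W$-norm.

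**Lemma 8.** *For large $a$ there is a real sequence $d$ such that $z\mapsto\mu(\mathcal K(z;d))$ is a real constant on $\overline\Omega$. As $a\to\infty$, this constant tends to $1$ and $\|d\|_{\ell^1}\to0$.*

*Proof.* Let $\Phi_a(d)\in\ell^1$ be the sequence of Fourier coefficients with indices $1,2,\dots$ of
$$s\mapsto\mu(\mathcal K(z(s);d)).$$
By Lemma 7, $\Phi_a$ is holomorphic and bounded on a ball in $\ell^1$, with radius and bound independent of $a$. For real $d$ we have $\mathcal K(\bar z;d)=\overline{\mathcal K(z;d)}$, so $\Phi_a(d)$ is real. By (12), $K_0(z(\cdot))\to K^\infty$ in $\mathcal W$. Therefore $\Phi_a(0)\to0$.

We next compute the derivative at $0$. Differentiating $\mu(\mathcal K)$ with respect to $d_n$ gives
$$\mu'(K_0)\big(\rho^nK_{-n}K_n\big)=\sum_{i,l}\zeta_{il}^{\,n}\,\mu'(K_0)\big(K_{n,i}(1/z)^TK_{n,l}(z)\big).$$
By (9), the coefficient of $\zeta_{il}^n$ converges, uniformly in $n$ and $z$, to the constant
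$$\gamma_{il}=(\theta\tilde e_i,\psi)(\theta\tilde e_l,\psi)(\theta e_i,\theta e_l).$$
In particular $\gamma_{12}=\gamma_{21}=\gamma$. We have $\zeta_{12}^n=s^n$ exactly. By (11), the powers of the other three functions converge uniformly in $n$ on $\mathbb S$. Hence, by (12), the derivative with respect to $d_n$ converges in $\mathcal W$, uniformly in $n$, to
$$\gamma s^n+(\gamma_{11}+\gamma_{22})\,r^{-n}+\gamma\,r^{-2n}s^{-n}.$$
Only the first term has a positive Fourier index. Thus $\Phi_a'(0)\to\gamma\,\mathrm{Id}$ in the operator norm of $\ell^1$.

Cauchy's estimates bound $\Phi_a''$ uniformly on a smaller ball. So, for large $a$, the map $d\mapsto d-\gamma^{-1}\Phi_a(d)$ is a contraction with constant $1/2$ of a fixed small real ball into itself. Its fixed point satisfies $\Phi_a(d)=0$ and $\|d\|_{\ell^1}\le2|\gamma|^{-1}\|\Phi_a(0)\|$.

For this $d$ put $\mu_d(z)=\mu(\mathcal K(z;d))$. It is holomorphic in $\Omega$ and continuous on $\overline\Omega$. Since $\mathcal K(1/z;d)=\mathcal K(z;d)^T$, it satisfies $\mu_d(1/z)=\mu_d(z)$. Hence $|\mu_d|$ attains its maximum over $\overline\Omega$ on $\Gamma$.

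The function $\mu_d(z(s))$ is holomorphic for $1/2<|s|<1$, and its boundary values on $|s|=1$ have no Fourier coefficients of positive index. These boundary values therefore extend continuously and holomorphically to $\{|s|>1\}\cup\{\infty\}$, with maximal modulus on the circle. By Morera's theorem, the two pieces form one holomorphic function on $\{|s|>1/2\}$. Its modulus has a maximum at a point of the unit circle, so it is constant. Thus $\mu_d$ is constant. It is real because $\mu_d(1)$ is real, and it tends to $1$ by Lemma 7. ∎

### 5.3 Existence of bound states

**Theorem 9.** *For every $\beta>0$ there are smooth functions $q_0$ and $p$ which satisfy Assumption 1 with this $\beta$ and have the following properties.*

*(i) Both $q_0$ and $q_0+p$ are bounded below by a positive constant. Every derivative of $p$ is $O(e^{-\beta|x_2|})$.*

*(ii) The point $0$ lies in a spectral gap of $-\Delta-q_0$.*

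*(iii) The point $0$ is an isolated eigenvalue of infinite multiplicity of $-\Delta-q_0-p$. It is a simple eigenvalue of the cell problem for every real quasi-momentum. Exponentially decaying bound states span a dense subspace of the eigenspace.*

*Proof.* Choose $\rho\le\min(1/4,e^{-\beta/2})$ and take $d$ from Lemma 8. Define $p$ by (8), with $b_0=1/\mu_d$ and $b_n=\rho^nd_n$ for $n\ge1$.

On the translates of the support of $\theta$, the function $q_0-\lambda$ has a positive lower bound independent of $a$. Since $b_0>0$ and $d\to0$, we get $q_0+p\ge\lambda$ for large $a$. We already know that $L_0$ is invertible. It is bounded below and has negative spectrum, since $2\sigma_0-\lambda\subset(-\infty,0)$, and it has positive spectrum. So $0$ lies in a gap.

Let $|z|=1$. Consider functions satisfying
$$u(x+a(-1,1))=z^{-1}u(x)$$
which are square integrable over one period strip. For such $u$, the equation $(L_0-p)u=0$ is equivalent to $u=L_0^{-1}pu$. Put $u_n=\theta\,u(\cdot+a(n,0))|_Q$. By (5), the solutions $u$ correspond bijectively to the square summable solutions of
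$$u_n=\sum_{n'\ge0}K_{n-n'}(z)\,b_{n'}u_{n'},\qquad n\ge0.$$

On $|z|=1$ we have $|w_i|\to c<1$, so $\sum_n\|K_n(z)\|\le C$. As $d$ is small, a Neumann series solves the equations with $n\ge1$ uniquely in terms of $u_0$. The remaining equation is
$$u_0=b_0\,\mathcal K(z;d)\,u_0.$$
By Lemma 8 and the choice of $b_0$, its solution space has dimension one for every $z$ on the unit circle.

On the period strip, $p$ is a relatively compact perturbation of an invertible operator. So $0$ is an isolated simple eigenvalue of every cell problem. The cell problems depend continuously on $z$ in the norm resolvent sense, after the usual periodization. By compactness of the circle, the rest of their spectra stays a fixed distance from $0$.

The direct integral decomposition now shows that $0$ is an isolated eigenvalue of $L_0-p$, of infinite multiplicity. Its spectral projection is a contour integral of the resolvent. By the Combes–Thomas estimate, it maps compactly supported functions to exponentially decaying ones, and these images are dense in the eigenspace.

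Finally, introduce the coordinates
$$y_1=\frac{x_2-x_1}{2a},\qquad y_2=\frac{x_1+x_2}{2a},$$
and multiply $q_0$ and $p$ by $2a^2$. This preserves the form of (1). The background becomes $\mathbb Z^2$-periodic, and the defect becomes $1$-periodic in $y_1$. Row $n$ lies at $y_2=n/2$. Hence $p$ vanishes for $y_2<-1$, and all its derivatives are $O(\rho^{2y_2})$. ∎

**Corollary 10.** *Let $1\le m\le N/2$. There is a real potential $V(x,y)$ on $\mathbb R^m\times\mathbb R^{N-m}$, smooth and bounded with all its derivatives and $\mathbb Z^m$-periodic in $x$, such that $-\Delta+V$ has an eigenvalue in $L^2(\mathbb R^N)$.*

*Proof.* Let $q=q_0+p$ be as in Theorem 9, with a bound state $u$. Take
$$V=-\sum_{i\le m}q(x_i,y_i)+\sum_{m<i\le N-m}v(y_i).$$
Then $\prod_{i\le m}u(x_i,y_i)\prod_{i>m}\phi(y_i)$ is an eigenfunction. ∎

**Remark 11.** Theorems 3 and 9 determine the decay needed to exclude bound states for all planar backgrounds: superexponential decay is sufficient, and no fixed exponential rate is. They do not decide whether singular continuous spectrum can occur, nor whether a line defect of bounded width in a three-dimensional crystal can have bound states.
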